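\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmno}{Theorem}
\newtheorem*{corno}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{recall}[lemma]{Recollection}
\newtheorem{construction}[lemma]{Construction}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\E}[1]{\mathbf{E}_{#1}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BPP}{\mathrm{BP}}
\newcommand{\BP}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ext}{\mathrm{Ext}}
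\newcommand{\mmod}{/\!\!/}

\title[A Hopkins--Mahowald theorem for $\BP{n}$]{A Hopkins--Mahowald theorem for truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, at every prime and height, that the Thom spectrum of the double loop map $\Omega^2 S^{2p^{n+1}+1}\to\BGL_1(\MU)$ detecting $v_{n+1}$ is $p$-completely a direct sum of even shifts of $\BP{n}$. It follows that every $p$-complete $\E{2}$-$\MU$-algebra in which $v_{n+1}$ vanishes receives a unital map from $\BP{n}$. This is an unconditional, $\MU$-linear form of the conjectural higher chromatic Hopkins--Mahowald theorem. The proof uses a power operation on the center of the Thom spectrum to bound its $p$-series, and then removes the higher $v_j$ on a flat cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

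Throughout, spectra are localized at a prime $p$. A theorem of Hopkins and Mahowald identifies $\FF_p$ with the Thom spectrum of a double loop map out of $\Omega^2S^3$. Equivalently, $\FF_p$ is the free $\E{2}$-ring with a nullhomotopy of $p$ \cite{Mah79,AB19}. In particular, the single relation $p=0$ in an $\E{2}$-ring $R$ produces a unital map $\FF_p\to R$, and so forces $R$ to split into Eilenberg--Mac Lane spectra. Splittings of this kind go back to Steinberger \cite[Chapter III]{BMMS86}.

Devalapurkar \cite{Dev24} proposed an extension to all heights. Assuming two conjectures, he showed that there is a map
\[
\Omega^2S^{2p^{n+1}+1}\to \BGL_1(X(p^{n+1}))
\]
detecting $v_{n+1}$ whose Thom spectrum is a sum of shifts of $\BP{n}$. Here $X(m)$ is Ravenel's Thom spectrum over $\Omega\mathrm{SU}(m)$. This prediction guides \cite{Dev23}, which confirms its consequences for topological Hochschild homology.

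Over $X(\infty)=\MU$ there is a canonical candidate for such a map, namely the double loop map determined by $v_{n+1}$. Its Thom spectrum $\MU\mmod v_{n+1}$ is the free $\E{2}$-$\MU$-algebra with a nullhomotopy of $v_{n+1}$. We prove that it has the predicted form.

\begin{thmno}[Theorem \ref{main}]
For every prime $p$ and every $n\geq 0$, there is a $p$-complete equivalence of spectra
\[
\MU\mmod v_{n+1}\simeq \BP{n}[\,z_i\mid i\geq 1,\ i\neq p-1,p^2-1,\dots,p^{n+1}-1\,],\qquad |z_i|=2i,
\]
compatible with units. The right-hand side denotes a sum of shifts of $\BP{n}$, one for each monomial in the $z_i$.
\end{thmno}

A single relation therefore suffices to construct maps \emph{out of} $\BP{n}$.

\begin{corno}[Corollaries \ref{universal} and \ref{over-bp}]
Let $R$ be an $\E{2}$-algebra over $\MU$, or over $\BPP$, with $v_{n+1}=0$ in $\pi_*R$. Then there is a unital map $\BP{n}\to R^\wedge_p$. After $p$-completion, every $R$-module $M$ is a retract of $\BP{n}\otimes M$, and every unital map $R\to\BP{n}$ has a section.
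\end{corno}

No evenness, connectivity or finiteness is assumed of $R$. As far as we know, both statements are new for all $n\geq 1$.

\begin{remark}
The higher $v_j$ do not vanish in $\MU\mmod v_{n+1}$, so the presentation of $\BP{n}$ as a quotient of $\MU$ does not give the map. Nor does the uniqueness theorem of Angeltveit--Lind \cite{AL17}, which concerns a single copy of $\BP{n}$. Different shifts of $\BP{n}$ can be attached to one another by odd-degree operations which are invisible in mod $p$ cohomology.
\end{remark}

The proof has three steps. Give $v_k$ the \emph{weight} $p^k$, where $v_0=p$, and let $\F^w$ be the ideal generated by the monomials in $v_0,\dots,v_n$ of weight at least $w$.
\begin{enumerate}
\item The ring $A=\pi_*(\MU\mmod v_{n+1})$ is the even part of the homotopy of the center of $\MU\mmod v_{n+1}$. The center is an $\E{3}$-ring, so $A$ carries a first-order deformation of Frobenius (Proposition \ref{frob-exists}).
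\item This operation multiplies weights by $p$ and relates $v_j$ to $v_{j+1}$. As a result, in a suitable coordinate, $v_j\in\F^{p^j}$ for $j>n$ (Proposition \ref{small}).
\item These bounds allow us to make any finite number of the higher $v_j$ vanish over a free $A$-algebra (Proposition \ref{cover}). A free algebra retracts onto $A$, and this gives the required map.
\end{enumerate}

\subsection{Some complements}

Quotients of $\MU$ such as $\BP{n}$ can be written as $\E{1}$-Thom spectra over $\MU$ by killing infinitely many classes \cite{BSS20,HW18}. See \cite{Cra26} for recent work on generalized Thom spectra and $\BP{n}$. Centers are used to supply $\E{3}$-structures in both \cite{Dev24} and \cite{HW22}. The idea that commutativity of a quotient of $\MU$ is governed by a truncated power operation is due to Strickland \cite{Str99}, and the description of that operation by an isogeny goes back to Quillen \cite{Qui71}.

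Our results have three limitations. The equivalence is only one of spectra, and only holds after $p$-completion. We do not decide the original statement over $X(p^{n+1})$. Finally, we do not obtain the splitting of $\mathrm{MString}\to\mathrm{tmf}$ sought in \cite{Dev24}. The relation available there has the form $v_3\in(2,v_1,v_2)$, which is weaker than what Definition \ref{admissible} asks for.

\section{Calculation of $\E{2}$-quotients}

\subsection{Review of $p$-typical formal group laws}

\begin{notation}
A \emph{graded ring} is a commutative ring $A=\bigoplus_{d\geq0}A_d$ with $A_0=\Z_{(p)}$ and each $A_d$ finitely generated over $\Z_{(p)}$. For an even ring spectrum we put $\pi_{2d}$ in degree $d$. Thus the Hazewinkel generator $v_j$ has degree $p^j-1$. We set $v_0=p$ and $I=(v_0,v_1,\dots)\subseteq\BPP_*$.

Write $\MU_*=\Z_{(p)}[v_j,x_i]$, where $j\geq 1$ and $i\neq p^k-1$. We choose $x_i$ in the kernel of the map $\MU_*\to\BPP_*$ classifying the universal $p$-typical law. Then $\BP{n}=\MU/(x_i,v_j\mid j>n)$. A map of spectra is \emph{unital} if it preserves the unit in $\pi_0$. Homology is taken with $\FF_p$-coefficients.
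\end{notation}

\begin{recall}\label{formulas}
We need two standard facts; see \cite[Section 4.3 and Appendix A2]{Rav86}.
\begin{enumerate}
\item[(a)] In $\BPP_*\BPP=\BPP_*[t_1,t_2,\dots]$, with $t_0=1$, we have
\[
\eta_R(v_j)\equiv\sum_{k=0}^j v_kt_{j-k}^{p^k}\pmod{I^2\cdot\BPP_*\BPP}.
\]
If $t_1=\dots=t_{j-1}=0$, then $\eta_R(v_k)=v_k$ for $k<j$, and $\eta_R(v_j)=v_j+pt_j$.
\item[(b)] Write $[p](z)=\sum_{i\geq1}a_iz^i$. Then $a_i\in I$ has degree $i-1$, we have $a_1=p$, and $p$ divides $ia_i$. For $j\geq1$, there is an integer $c_j\equiv1\pmod p$ such that $a_{p^j}-c_jv_j$ is a polynomial in $v_1,\dots,v_{j-1}$.
\end{enumerate}
\end{recall}

Fix $n\geq0$ from now on.

\begin{definition}
Let $A$ be a graded ring with a graded $p$-typical formal group law. Let $\F^wA$ be the ideal generated by the monomials $v_0^{\beta_0}\cdots v_n^{\beta_n}$ with $\sum_k\beta_kp^k\geq w$.
\end{definition}

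\begin{lemma}\label{weights}
Suppose that $v_k\in\F^{p^k}A$ for all $k\leq j$; this is automatic if $j\leq n$. Then every element of $I$ of degree $i-1$ which is a polynomial in $v_1,\dots,v_j$ maps into $\F^iA$.
\end{lemma}

\begin{proof}
Such an element is a $\Z_{(p)}$-linear combination of monomials $v_0^{\beta_0}\cdots v_j^{\beta_j}$ with $|\beta|:=\sum_k\beta_k\geq1$ and $\sum_k\beta_k(p^k-1)=i-1$. For these, $\sum_k\beta_kp^k=i-1+|\beta|\geq i$.
\end{proof}

\subsection{Statement of the main theorem}

It costs nothing to allow more general bases. Let $W$ be a connective $\E{\infty}$-$\MU$-algebra of finite type with $\pi_0W=\Z_{(p)}$, such that $\pi_*W$ is even and free over $\MU_*$. Examples are $\MU$, $\MU\otimes\mathrm{MSU}$ and $\MU\otimes\MU\langle6\rangle$. Put $d=2p^{n+1}-2$.

\begin{definition}\label{admissible}
A class $x\in\pi_dW$ is \emph{admissible} if, for some map of homotopy ring spectra $\BPP\to W$,
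\[
x-v_{n+1}\in p\,\pi_*W+\F^{p^{n+1}}\pi_*W.
\]
\end{definition}

\begin{example}
By Lemma \ref{weights}, the image of any polynomial generator of $\BPP_*$ in $\pi_d$ is admissible up to a unit. This covers the Hazewinkel and Araki generators, and the coefficient $a_{p^{n+1}}$ of the $p$-series.
\end{example}

\begin{recall}
Let $W\mmod x$ be the pushout in $\E{2}$-$W$-algebras of the two maps from the free algebra on $\Sigma^dW$ to $W$ given by $x$ and by $0$. It maps to every $\E{2}$-$W$-algebra in which $x$ vanishes. By \cite{AB19}, it is the Thom spectrum of the double loop map $\Omega^2S^{d+3}\to\BGL_1(W)$ determined by $x$.
\end{recall}

\begin{theorem}\label{main}
Let $x\in\pi_dW$ be admissible.
\begin{enumerate}
\item[(a)] There is a unital map $\BP{n}\to(W\mmod x)^\wedge_p$.
\item[(b)] Any such map extends to a $p$-complete equivalence between a sum of even shifts of $\BP{n}$ and $W\mmod x$. If $W=\MU$, the summands are indexed by the monomials in classes $z_i$ of dimension $2i$, where $i\geq1$ and $i\neq p-1,\dots,p^{n+1}-1$.
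\end{enumerate}
\end{theorem}

\begin{corollary}\label{universal}
Let $R$ be an $\E{2}$-$W$-algebra in which an admissible class $x$ vanishes.
\begin{enumerate}
\item[(a)] There is a unital map $\BP{n}\to R^\wedge_p$.
\item[(b)] For every left $R$-module $M$, the map $M^\wedge_p\to(\BP{n}\otimes M)^\wedge_p$ has a retraction.
\item[(c)] Every unital map $R\to\BP{n}$ has a section after $p$-completion.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), compose the map of Theorem \ref{main}(a) with the completion of $W\mmod x\to R$. For (b), use $\BP{n}\otimes M\to R^\wedge_p\otimes M\to M^\wedge_p$. For (c), the cohomology of $\BP{n}$ is a cyclic module over the Steenrod algebra, so a unital self-map of $\BP{n}^\wedge_p$ is an equivalence.
\end{proof}

\begin{corollary}\label{over-bp}
Give $\BPP$ the $\E{4}$-structure of \cite{BM13}. The conclusions of Corollary \ref{universal} hold for every $\E{2}$-$\BPP$-algebra $R$ in which $v_{n+1}=0$.
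\end{corollary}

\begin{proof}
There is an $\E{4}$-map $\BPP\to\MU$ \cite{BM13}, and it makes $\MU$ a free $\BPP$-module on a basis containing $1$. So $\MU\otimes_{\BPP}R$ is an $\E{2}$-$\MU$-algebra with a unital map to $R$. An admissible class vanishes in it, which gives (a). Parts (b) and (c) follow as before.
\end{proof}

\begin{remark}
One cannot replace $\E{2}$ by $\E{1}$. The $\E{1}$-$\MU$-algebra $\MU/v_{n+1}$ has nonzero $K(n+2)$-homology, so it violates Corollary \ref{universal}(b).
\end{remark}

\subsection{The Adams spectral sequence}

For the rest of the article, $x$ is admissible and $T=W\mmod x$.

\begin{prop}\label{even}
\begin{enumerate}
\item[(a)] The ring $\pi_*T$ is even, torsion-free and of finite type, with $\pi_0T=\Z_{(p)}$. The map $\pi_*W\to\pi_*T$ is rationally surjective.
\item[(b)] Let $V\subseteq\HH_*T$ be the primitives for the coaction of the dual Steenrod algebra $\mathcal{A}_*$. Then $V$ is even and lies in the Hurewicz image. Moreover, $\HH_*T$ and $\HH_*\BP{n}\otimes V$ have the same Poincar\'e series.
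\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal{P}_*=\HH_*\BPP\subseteq\mathcal{A}_*$. Let $\Lambda=\mathcal{A}_*\otimes_{\mathcal{P}_*}\FF_p$, which is exterior on primitive classes $\tau_j$ of dimension $2p^j-1$, for $j\geq0$. Write $\Lambda=\Lambda_{\leq n}\otimes\Lambda_{>n}$ according to the index $j$.

In terms of the generators $v_i\in\MU_*$, we have $x=v_{n+1}+\sum_{i\leq n}v_iw_i$ for some $w_i\in\pi_*W$. Hence $x$ has zero Hurewicz image, and $\FF_p\otimes T$ is the free $\E{2}$-algebra over $\FF_p\otimes W$ on a class $e$ of dimension $d+1$. By \cite[Chapter III]{CLM76}, there is an additive isomorphism
\begin{equation}\label{homology}
\HH_*T\cong\HH_*W\otimes\Lambda_{>n}\otimes\FF_p[y_j\mid j\geq n+2],\qquad|y_j|=2p^j-2.
\end{equation}

The $\E{\infty}$-map $W\to\FF_p$ extends to an $\E{2}$-map $T\to\FF_p$. This gives a map of comodule algebras $\HH_*T\to\mathcal{A}_*\to\Lambda$. Since $v_i$ is detected by the Milnor primitive $Q_i$, the formula for $x$ shows that $e$ maps to a nonzero multiple of $\tau_{n+1}$. The subalgebra $\mathcal{P}_*$ is the image of $\HH_*\MU$, so the Dyer--Lashof operations descend to $\Lambda$. There, the top $\E{2}$-operation takes $\tau_j$ to $\pm\tau_{j+1}$ \cite[Theorems III.2.2 and III.2.3]{BMMS86}. Thus $\HH_*T\to\Lambda_{>n}$ is surjective.

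By the Milnor--Moore theorem \cite{MM65}, $\HH_*T$ is a cofree $\Lambda_{>n}$-comodule. Its $\Lambda_{>n}$-primitives $V'$ are even by \eqref{homology}, so $\Lambda_{\leq n}$ coacts trivially on them. The Adams $E_2$-page for $\BPP\otimes T$ is therefore
\[
\Ext_\Lambda(\FF_p,\HH_*T)\cong\Ext_{\Lambda_{\leq n}}(\FF_p,V')\cong\FF_p[q_0,\dots,q_n]\otimes V'.
\]
It lies in even stems and has no $q_0$-torsion. As $T$ is complex oriented, $\BPP\otimes T$ is a sum of shifts of $T$ indexed by a basis of $\mathcal{P}_*$. So the $E_2$-page for $T$ has the same two properties, and the spectral sequence collapses. It follows that $\pi_*T$ is even and torsion-free, and that $V$ is even and spherical. Comparing zero-lines gives $V'\cong\mathcal{P}_*\otimes V$. Since $\HH_*\BP{n}\cong\mathcal{P}_*\otimes\Lambda_{>n}$, this proves (b).

Finally, $S^{d+1}\to\Omega^2S^{d+3}$ is a rational equivalence, and hence so is $W/x\to T$. As $T$ is even, this gives the rational surjectivity.
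\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Lift a basis of $V$ containing $1$ to $\pi_*T$. Multiplying the given map by these lifts, we get a map from a sum of even shifts of $\BP{n}$ to $T^\wedge_p$. On homology it is a comodule map $\HH_*\BP{n}\otimes V\to\HH_*T$. The primitives of the source are $1\otimes V$, on which the map is injective. So the map is injective, and it is bijective by Proposition \ref{even}(b). When $W=\MU$, the Poincar\'e series of $V$ can be read off from \eqref{homology}.
\end{proof}

The remaining sections prove Theorem \ref{main}(a).

\section{A Frobenius on the center}

\subsection{The center of $W\mmod x$}

\begin{recall}
An $\E{2}$-$W$-algebra $T$ has a center $Z$. This is an $\E{3}$-$W$-algebra with an $\E{2}$-map $Z\to T$. Its underlying module is the endomorphism object of $T$ in the category of $\E{2}$-$T$-modules \cite[Section 5.3.1]{Lur17}. If $L_T$ is the $\E{2}$-cotangent complex over $W$, the fiber of $Z\to T$ is the spectrum of $\E{2}$-$T$-module maps $\Sigma^2L_T\to T$; see \cite{Fra13} or \cite[Theorem 7.3.5.1]{Lur17}.
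\end{recall}

\begin{lemma}\label{center}
For $T=W\mmod x$, the groups $\pi_*Z$ are torsion-free, and $\pi_{2*}Z\to\pi_{2*}T$ is an isomorphism of rings.
\end{lemma}

\begin{proof}
By the pushout defining $T$, the module $L_T$ is free on $\Sigma^{d+1}W$. So there is a fiber sequence
\[
Z\to T\xrightarrow{\ \partial\ }\Sigma^{-d-2}T.
\]
The unit $W\to T$ factors through $Z$, so $\pi_*\partial$ kills the image of $\pi_*W$. By Proposition \ref{even}(a), this forces $\pi_*\partial=0$. Both claims follow because $T$ is even and torsion-free, and $d$ is even.
\end{proof}

\subsection{Constructing the Frobenius}

\begin{definition}
Let $A$ be a $p$-torsion-free commutative ring with a formal group law $G$. A \emph{Frobenius structure} on $(A,G)$ consists of the following data:
\begin{itemize}
\item an element $\varpi\in A$, for which we set $\widetilde A=A[\chi]/(\chi^2,\,p-\varpi\chi)$;
\item a ring map $P:A\to\widetilde A$ with $P(a)\equiv a^p\pmod\chi$;
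\item a homomorphism $f:G\to P_*G$ over $\widetilde A$ with $f(z)\equiv z^p\pmod\chi$ and $f'(0)=\chi$.
\end{itemize}
\end{definition}

\begin{remark}\label{rules}
In $\widetilde A$ we have $p\chi=p^2=0$. Since $A$ is $p$-torsion-free, $\chi\widetilde A\cong A/p$. So there is a unique function $Q:A\to A/p$ with $P(a)=a^p+Q(a)\chi$. It satisfies
\[
Q(ab)=a^pQ(b)+b^pQ(a),\qquad Q(a+b)=Q(a)+Q(b)-\varpi\,\frac{(a+b)^p-a^p-b^p}{p}.
\]
If $\phi:G\to G'$ is a strict isomorphism over $A$, then $P$ and $(P_*\phi)\circ f\circ\phi^{-1}$ form a Frobenius structure on $(A,G')$.
\end{remark}

\begin{recall}\label{quillen}
Consider the total power operation
\[
P:\MU^{2k}(X)\to\MU^{2pk}(X\times B\Sigma_p);
\]
see \cite{Qui71} and \cite[Section 2]{LN12}. It is multiplicative, and
\[
P(a+b)=P(a)+P(b)+\sum_{0<i<p}a^ib^{p-i}\,\mathrm{tr}_i,
\]
where $\mathrm{tr}_i$ is the transfer of $1$ from $\Sigma_i\times\Sigma_{p-i}$. Each $\mathrm{tr}_i$ is a unit multiple of the transfer $\mathrm{tr}$ of $1$ from the trivial group. The same formulas hold in any $\E{\infty}$-$\MU$-algebra.

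Let $z$ be the Euler class of the tautological line bundle $L$ on $\mathbf{C}P^\infty$. Then $f(z):=P(z)$ is the Euler class of $L\otimes\mathbf{C}^p$. It restricts to $z^p$ over a point of $B\Sigma_p$, and $f'(0)$ is the Euler class $\chi$ of the reduced permutation representation. By naturality, $f$ is a homomorphism $G\to P_*G$ modulo $\mathrm{tr}$, where $G$ is the universal law.
\end{recall}

\begin{construction}\label{operation}
Let $B=\mathrm{Conf}_p(\mathbf{R}^3)/\Sigma_p$. Its reduced $\Z_{(p)}$-cohomology is a single $\Z/p$ in dimension $2p-2$, generated by $\chi$ \cite[Chapter III]{CLM76}. So if $Y$ is an $\MU$-algebra with torsion-free homotopy, then
\[
Y^*(B)=Y^*[\chi]/(\chi^2,p\chi).
\]
The restriction of $\mathrm{tr}$ to $B$ is a unit multiple of $p-\varpi\chi$, for some $\varpi\in\pi_{2p-2}\MU$.

Now let $Y$ be any $\E{3}$-$\MU$-algebra, and let $a\in\pi_{2k}Y$. The $p$th $\E{3}$-extended power of $S^{2k}$ is the Thom spectrum of $(\mathbf{C}^p)^{\oplus k}$ over $B$. The Thom isomorphism therefore gives a class $P(a)\in Y^{-2pk}(B)$, which restricts to $a^p$ over a point. This operation is natural for $\E{3}$-maps and compatible with external products. For $\E{\infty}$-algebras it is the restriction of the operation in Recollection \ref{quillen}.
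\end{construction}

\begin{prop}\label{frob-exists}
The ring $A=\pi_{2*}T$, with its formal group law, admits a Frobenius structure.
\end{prop}

\begin{proof}
By Lemma \ref{center}, $A=\pi_{2*}Z$, and the quotient of $Z^{2*}(B)$ by $\mathrm{tr}$ is $\widetilde A$. Construction \ref{operation} defines $P$ on homogeneous elements of $A$. It is compatible with the operation on $\MU_*$, and the formal group law of $A$ comes from $\MU_*$. So Recollection \ref{quillen} supplies $f$, provided that $P$ is additive and multiplicative. This needs an argument, because $Z$ is only an $\E{3}$-algebra.

Elements of degree zero come from $\MU$. It thus suffices to treat $a\in\pi_kZ$ and $b\in\pi_lZ$ with $k,l$ even and positive. They determine an $\E{3}$-map
\[
g:\Fr(a,b)=\MU[\Omega^3(S^{k+3}\vee S^{l+3})]\to Z
\]
from the free $\E{3}$-$\MU$-algebra. By the Hilton--Milnor theorem \cite[Chapter XI]{Whi78}, multiplication identifies $\Fr(a,b)$ with a tensor product of free $\E{3}$-algebras on one generator. The factors are $\Fr(a)$, $\Fr(b)$, and one factor $\Fr(w)$ for each basic Whitehead product $w$ of length at least $2$.

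We claim that $g(w)=0$ for each such $w$. By Proposition \ref{even}(a), there is an integer $m\neq0$ such that $ma$ and $mb$ come from $\pi_*W$. Precomposing $g$ with the degree $m$ maps of the two spheres replaces $(a,b)$ by $(ma,mb)$, and multiplies $g(w)$ by a power of $m$. The new map factors through $W$, hence through the free $\E{\infty}$-algebra $\MU[\Omega^\infty\Sigma^\infty(S^k\vee S^l)]$, where Whitehead products vanish. Since $\pi_*Z$ is torsion-free, the claim follows.

So $g$ restricts to the augmentation on each $\Fr(w)$. The same is true of the $\E{3}$-map
\[
\Fr(a,b)\to U:=\Fr(a)\otimes_\MU\Fr(b).
\]
Therefore, on the cohomology of the finite complex $B$, the map $g$ agrees with the composite $\Fr(a,b)\to U\to Z\otimes_\MU Z\to Z$. It is now enough to compute $P(ab)$ and $P(a+b)$ in $U$.

Compatibility with external products gives $P(ab)=P(a)P(b)$. For the sum, assume $k=l$, and decompose $U$ by arity in $a$ and in $b$. The components of $P(a+b)$ in arities $(p,0)$ and $(0,p)$ are $P(a)$ and $P(b)$. For $i<p$, the space $\mathrm{Conf}_i(\mathbf{R}^3)/\Sigma_i$ is $\Z_{(p)}$-acyclic. So in arity $(i,p-i)$ with $0<i<p$, the map from $U$ to the free $\E{\infty}$-algebra is an equivalence. By Recollection \ref{quillen}, the component in this arity is $a^ib^{p-i}\mathrm{tr}_i$, which vanishes in $\widetilde A$.
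\end{proof}

\subsection{Bounding the $p$-series}

\begin{prop}\label{small}
Let $A$ be a torsion-free graded ring with a graded $p$-typical formal group law $G$ and a Frobenius structure. Suppose that $v_{n+1}\in pA+\F^{p^{n+1}}A$. Then, for every $N$, the law $G$ is strictly isomorphic to a graded $p$-typical law which has the same $v_1,\dots,v_n$ and satisfies
\[
v_j\in\F^{p^j}A\quad\text{for all }j\leq N.
\]
\end{prop}

\begin{proof}
Write $\F^w=\F^wA$. Suppose that $j>n$ and $v_j\in py+\F^{p^j}$, where $y$ is homogeneous. By Recollection \ref{formulas}(a), the coordinate change with $t_j=-y$ and all other $t_i$ zero moves $v_j$ into $\F^{p^j}$. It does not change the earlier $v_k$, the filtration, or the map $P$. In particular, we may assume that $v_{n+1}\in\F^{p^{n+1}}$. By induction, it then suffices to prove the following:
\begin{equation}\label{step}
\text{if $j\geq n+1$ and $v_k\in\F^{p^k}$ for all $k\leq j$, then $v_{j+1}\in pA+\F^{p^{j+1}}$.}
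\end{equation}

Write $f(z)=z^p+\chi h(z)$, where $h(z)=z+\cdots$ has coefficients in $A/p$. Define $C(z)$ by $[p](z)^p=\sum_ia_i^pz^{pi}+pC(z)$. The identity $[p]_{P_*G}(f(z))=f([p]_G(z))$ reads
\[
\sum_i\bigl(a_i^p+Q(a_i)\chi\bigr)\bigl(z^{pi}+i\chi z^{p(i-1)}h(z)\bigr)=\sum_ia_i^pz^{pi}+pC(z)+\chi h([p](z)).
\]
Since $p$ divides $ia_i$, and $p=\varpi\chi$, we obtain
\begin{equation}\label{key}
\sum_iQ(a_i)z^{pi}\equiv h([p](z))+\varpi C(z)\pmod p.
\end{equation}

Let $j\geq0$, and suppose that $v_k\in\F^{p^k}$ for all $k\leq j$. By Lemma \ref{weights}, $a_i\in\F^i$ for $i<p^{j+1}$, and $a_{p^{j+1}}\equiv v_{j+1}$ modulo $pA+\F^{p^{j+1}}$. On the right of \eqref{key}, the coefficient of $z^{p^{j+1}}$ is $a_{p^{j+1}}$ plus an $A$-linear combination of products $a_{i_1}\cdots a_{i_s}$ with $s\geq2$ and $i_1+\dots+i_s=p^{j+1}$. Hence
\begin{equation}\label{next}
Q(a_{p^j})\equiv v_{j+1}\pmod{pA+\F^{p^{j+1}}}.
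\end{equation}

Next we show that $Q$ multiplies weights by $p$. Let
\[
J^w=\{a\in\F^w\mid Q(a)\text{ lies in the image of }\F^{pw}\}.
\]
By Remark \ref{rules}, $J^w$ is an ideal, $J^{w+1}\subseteq J^w$, and $J^wJ^{w'}\subseteq J^{w+w'}$. For $0\leq k\leq n$ we have $v_{k+1}\in\F^{p^{k+1}}$, so \eqref{next} gives $a_{p^k}\in J^{p^k}$. For $k=0$, this says that $v_0\in J^1$. For $1\leq k\leq n$, the difference $a_{p^k}-c_kv_k$ is a combination of monomials in $v_0,\dots,v_{k-1}$ of weight at least $p^k$. By induction on $k$, it lies in $J^{p^k}$, and hence so does $v_k$. Therefore $J^w=\F^w$ for all $w$.

In the situation of \eqref{step}, we have $a_{p^j}\in\F^{p^j}=J^{p^j}$. The conclusion now follows from \eqref{next}.
\end{proof}

\section{Removing the higher $v_j$ on a flat cover}

We would like to solve $\eta_R(v_j)=0$ for $j>n$. To first approximation, these equations say that
\[
pt_j+v_1t_{j-1}^p+\dots+v_nt_{j-n}^{p^n}=-v_j.
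\]
If we treat $p$ as a variable in characteristic $p$ and take $p^j$th roots, the system becomes linear. We solve the linear system first.

\subsection{A band matrix}

\begin{notation}
Fix $N>n$, and set $q=p^{N+n+1}$. Let $r_0,\dots,r_n$ be variables; $r_k$ will be a $q$th root of $v_k$. Give $r_k$ the weight $p^k/q$, and let $\mathcal{M}(w)$ be the finite set of monomials in the $r_k$ of weight $w$. For $n<j\leq N$ and $0\leq k\leq n$, put
\[
\rho_{j,k}=r_k^{q/p^j},
\]
which has weight $p^{k-j}$. Let $\Phi$ be the matrix over $\FF_p[r_0,\dots,r_n]$ with rows $n<j\leq N$ and columns $1\leq i\leq N$, whose $(j,i)$ entry is $\rho_{j,j-i}$ if $0\leq j-i\leq n$, and zero otherwise.
\end{notation}

\begin{lemma}\label{band}
The matrix $\Phi$ induces a surjection
\[
\bigoplus_{i=1}^N\FF_p\{\mathcal{M}(1-p^{-i})\}\longrightarrow\bigoplus_{j=n+1}^N\FF_p\{\mathcal{M}(1)\}.
\]
\end{lemma}

\begin{proof}
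Every nonzero entry in column $i$ has weight $p^{-i}$, so $\Phi$ and its minors are homogeneous for the weight. By Cramer's rule, the cokernel of $\Phi$ is killed by the ideal $D$ of maximal minors. It therefore suffices to show that $\mathcal{M}(1)\subseteq D$.

Let $\nu\in\mathcal{M}(1)$. We first find integers $n\geq k_{n+1}\geq\dots\geq k_N\geq0$ such that $\delta=\prod_j\rho_{j,k_j}$ divides $\nu$. Start with the monomial $\nu$ at the position $(j,k)=(n+1,n)$, and repeat the following step.
\begin{itemize}
\item If $\rho_{j,k}$ divides the current monomial, divide by it, set $k_j=k$, and move to $(j+1,k)$.
\item Otherwise, delete all remaining factors of $r_k$, and move to $(j,k-1)$.
\end{itemize}
Stop when $j=N+1$ or $k=-1$. At the $s$th step we have $k-j=-s$, so this step removes weight at most $p^{-s}$. If we reached $k=-1$, then all of $\nu$ would have been removed in finitely many steps. Its weight would be less than $\sum_{s\geq1}p^{-s}\leq1$, which is false. So we reach $j=N+1$, and $\delta$ exists.

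The indices $i_j=j-k_j$ are strictly increasing and lie between $1$ and $N$. The monomial $\delta$ is the diagonal term of the minor $\Delta$ on these columns. Introduce an auxiliary grading in which $r_k$ has size $p^{2k}$. Then a nonzero $(j,i)$ entry of $\Phi$ has size $q\,p^jp^{-2i}$. By the rearrangement inequality, every other term of $\Delta$ has strictly larger size than $\delta$.

Multiplying $\Delta$ by $\nu/\delta$, we see that $\nu$ is congruent modulo $D$ to a combination of elements of $\mathcal{M}(1)$ of strictly larger size. As $\mathcal{M}(1)$ is finite, descending induction on size gives $\nu\in D$.
\end{proof}

\subsection{Constructing the cover}

\begin{prop}\label{cover}
Let $A$ be a graded ring with a graded $p$-typical formal group law $G$ such that $v_j\in\F^{p^j}A$ for all $j\leq N$. Then there is an $A$-algebra $A'$ with the following properties, in which gradings are ignored.
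\begin{enumerate}
\item[(a)] $A'$ is a quotient of a finitely generated polynomial $A$-algebra by a regular sequence.
\item[(b)] $A'$ is a free $A$-module on a basis containing $1$.
\item[(c)] Over $A'$, the law $G$ is strictly isomorphic to a $p$-typical law with $v_{n+1}=\dots=v_N=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let
\[
A^+=A[r_0,\dots,r_n]/(r_k^q-v_k\mid0\leq k\leq n).
\]
This is free over $A$. It is graded by $\frac1q\Z_{\geq0}$, with $r_k$ in degree $(p^k-1)/q$. If a monomial $\mu$ in the $r_k$ has $|\mu|$ factors, its degree is its weight minus $|\mu|/q$. The degree zero part of $A^+$ is the local ring $\Z_{(p)}[p^{1/q}]$. Let $\mathfrak n$ be the ideal generated by $r_0$ and the elements of positive degree, so that $A^+/\mathfrak n=\FF_p$.

For $1\leq i\leq N$ and $\mu\in\mathcal{M}(1-p^{-i})$, adjoin a variable $\sigma_{i,\mu}$ of degree $|\mu|/q>0$. In the polynomial ring $A^+[\sigma]$, put
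\[
t_i=\sum_\mu(\mu\,\sigma_{i,\mu})^{p^i},
\]
and put $t_i=0$ for $i>N$. Then $t_i$ is homogeneous of degree $p^i-1$. These elements define a strict isomorphism between $G$ and a $p$-typical law with parameters $v_j'=\eta_R(v_j)\in A^+[\sigma]$.

For $n<j\leq N$ and $\nu\in\mathcal{M}(1)$, define a homogeneous linear form
\[
\ell_{j,\nu}=\sum_{k\,:\,\rho_{j,k}\mid\nu}\sigma_{j-k,\ \nu/\rho_{j,k}}.
\]
These are the coordinates of the map in Lemma \ref{band}, so they are linearly independent over $\FF_p$. We claim that there are homogeneous elements $E_{j,\nu}\in A^+[\sigma]$ such that
\begin{equation}\label{expansion}
v_j'=\sum_{\nu\in\mathcal{M}(1)}\nu^{p^j}E_{j,\nu},\qquad E_{j,\nu}\equiv\ell_{j,\nu}^{\,p^j}\pmod{\mathfrak nA^+[\sigma]}.
\end{equation}

To prove this, let $\mathfrak b_j=\sum_\nu\nu^{p^j}\mathfrak nA^+[\sigma]$. We must show that $v_j'\equiv\sum_\nu(\nu\,\ell_{j,\nu})^{p^j}$ modulo $\mathfrak b_j$. Let $\mathcal{F}^w\subseteq A^+[\sigma]$ be the ideal generated by the monomials in the $r_k$ of weight at least $w$. Then $t_i\in\mathcal{F}^{p^i-1}$, and $v_k\in\mathcal{F}^{p^k}$ for all $k\leq N$.

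\smallskip
\emph{Step 1: $\mathcal{F}^{p^j+1}\subseteq\mathfrak b_j$.} Write a monomial of weight at least $p^j+1$ as $\lambda^{p^j}\lambda'$, where all exponents in $\lambda'$ are less than $p^j$. The weight of $\lambda'$ is less than $p^{j+n+1}/q\leq1$, so the weight of $\lambda$ exceeds $1$. List the factors of $\lambda$ in order of decreasing weight. Each weight divides the earlier ones and divides $1$, so some initial segment has total weight exactly $1$. Thus $\lambda$ is a proper multiple of some $\nu\in\mathcal{M}(1)$, as needed.

\smallskip
\emph{Step 2: the terms in $I^2$.} The error in Recollection \ref{formulas}(a) is a combination of monomials $v^\beta t^\gamma$ of degree $p^j-1$ with $|\beta|\geq2$, where $v_0=p$ is counted. For these,
\[
\sum_k\beta_kp^k+\sum_i\gamma_i(p^i-1)=p^j-1+|\beta|\geq p^j+1.
\]
So they lie in $\mathfrak b_j$ by Step 1.

\smallskip
\emph{Step 3: the terms $v_kt_{j-k}^{p^k}$.} The cross terms in the expansion of the $p^k$th power contribute to $p\mathcal{F}^{p^j}\subseteq\mathcal{F}^{p^j+1}$. So, modulo $\mathfrak b_j$, we may replace $v_kt_{j-k}^{p^k}$ by
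\[
\sum_\mu v_k(\mu\,\sigma_{j-k,\mu})^{p^j}.
\]
When $k=j$, this is to be read with $\mu=\sigma_{0,1}=1$.

If $k\leq n$, then $v_k=\rho_{j,k}^{p^j}$ and $\rho_{j,k}\mu\in\mathcal{M}(1)$. Since $p\in\mathfrak n$, these terms add up to $\sum_\nu(\nu\,\ell_{j,\nu})^{p^j}$ modulo $\mathfrak b_j$.

If $k>n$, write $v_k$ as a sum of terms $mc$, where $c\in A$ is homogeneous and $m=v_0^{\beta_0}\cdots v_n^{\beta_n}$ has weight at least $p^k$. The weight of $m$ is an integer. If it exceeds $p^k$, Step 1 applies. If it equals $p^k$, then $|\beta|\geq2$, so $c$ has degree $|\beta|-1>0$ and lies in $\mathfrak n$. Moreover, $m$ is the $q$th power of a monomial in $r_0,\dots,r_n$, so $m\mu^{p^j}=\nu^{p^j}$ for some $\nu\in\mathcal{M}(1)$. In both cases the contribution lies in $\mathfrak b_j$. This proves \eqref{expansion}.

\smallskip
Define $A'=A^+[\sigma]/(E_{j,\nu})$. Property (c) follows from \eqref{expansion}. Since the $\ell_{j,\nu}$ are linearly independent, the elements $\ell_{j,\nu}^{\,p^j}$ generate a polynomial subring of $\FF_p[\sigma]$. Over this subring, $\FF_p[\sigma]$ is free on a homogeneous basis containing $1$. Lift this basis to homogeneous elements $e_\alpha\in A^+[\sigma]$, one of which is $1$.

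The products of the $e_\alpha$ with the monomials in the $E_{j,\nu}$ reduce modulo $\mathfrak n$ to an $\FF_p$-basis of $\FF_p[\sigma]$. The $A^+$-module $A^+[\sigma]$ is graded free, with finitely many generators below any given degree. By the graded Nakayama lemma, these products form an $A^+$-basis. So $A^+[\sigma]$ is free on the $e_\alpha$ over the polynomial ring $A^+[E_{j,\nu}]$. It follows that the $E_{j,\nu}$ form a regular sequence and that $A'$ is free over $A^+$ on the $e_\alpha$. This gives (a) and (b).
\end{proof}

\subsection{Realizing the cover}

\begin{recall}\label{quotients}
Let $S$ be an $\E{2}$-ring with even homotopy, and let $s_1,s_2,\dots$ be homogeneous elements of $\pi_*S$. By the main theorem of \cite{HW18}, $S/(s_1,s_2,\dots)$ admits the structure of an $\E{1}$-$S$-algebra.
\end{recall}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $A=\pi_{2*}T$, and give it the $p$-typical law for which $x$ is admissible. Since $x=0$ in $A$, we have $v_{n+1}\in pA+\F^{p^{n+1}}A$. By Proposition \ref{frob-exists} and Remark \ref{rules}, this law has a Frobenius structure.

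Fix $N>n$. Propositions \ref{small} and \ref{cover} produce an algebra
\[
A'=A[y_1,\dots,y_m]/(f_1,\dots,f_s),
\]
where the $f_i$ form a regular sequence and $A'$ is $A$-free on a basis containing $1$. They also produce a strict isomorphism over $A'$ between the formal group law of the $\MU$-algebra $T$ and a $p$-typical law $G'$ with $v_{n+1}=\dots=v_N=0$.

Let $\mathrm{MUP}$ be periodic complex bordism, with periodicity class $u$. Identify $\pi_0(T\otimes_\MU\mathrm{MUP})$ with the ungraded ring $A$. Consider the $\E{2}$-ring
\[
S=(T\otimes_\MU\mathrm{MUP})\otimes\Sigma^\infty_+\Z_{\geq0}^m\otimes\MU.
\]
It is even, with
\[
\pi_*S=A[u^{\pm1}][y_1,\dots,y_m][b_1,b_2,\dots].
\]
Here the $b_i$ are the coefficients of the universal strict isomorphism between the law of $T$ and the law of the last tensor factor. Let $\beta_i\in A[y_1,\dots,y_m]$ lift the corresponding coefficients of our isomorphism over $A'$, and set
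\[
X=S/(f_1,\dots,f_s,\ b_1-u\beta_1,\ b_2-u^2\beta_2,\ \dots).
\]
This sequence is regular, so $\pi_*X=A'[u^{\pm1}]$. We use two structures on $X$.

First, $X$ is a $T$-module, and $\pi_*X$ is a free graded $\pi_*T$-module on a basis containing $1$. So $X$ is a sum of shifts of $T$, and there is a unital map $X\to T$.

Second, by Recollection \ref{quotients}, $X$ is an $\E{1}$-$\MU$-algebra through the last tensor factor of $S$. The resulting map $\MU_*\to\pi_*X$ classifies $G'$, rescaled by $u$. It therefore kills all the $x_i$ and $v_{n+1},\dots,v_N$. For each such class $g$, choose a unital $\MU$-module map $\MU/g\to X$. Multiplying finitely many of these in $X$ gives a unital map from
\[
K_N=\MU/(x_i,v_j\mid i<p^N,\ n<j\leq N)
\]
to $X$. Composing, we obtain a unital map $K_N\to T$.

The connectivity of $K_N\to\BP{n}$ tends to infinity with $N$. Write $\BP{n}$ as the colimit of its finite $p$-local skeleta $Y_k$. Each $Y_k\to\BP{n}$ lifts to some $K_N$, so the set of unital classes in $[Y_k,T^\wedge_p]$ is nonempty. It is a closed subset of a finitely generated $\Z_p$-module, hence compact. So the inverse limit of these sets is nonempty. By the Milnor sequence, any element of the limit comes from a unital map $\BP{n}\to T^\wedge_p$.
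\end{proof}

\end{document}
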